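\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\tG}{\widetilde{G}}
\newcommand{\tH}{\widetilde{H}}
\newcommand{\bs}{\backslash}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
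\DeclareMathOperator{\hgt}{ht}

\title[The Prasad--Takloo-Bighash conjecture]{The conjecture of Prasad and Takloo-Bighash and Waldspurger's formula for central simple algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be a central simple $F$-algebra of degree $2n$ containing a quadratic extension $E$ of $F$, and let $H$ be the centralizer of $E$ in $G=A^\times$. When $F$ is $p$-adic we prove the conjecture of Prasad and Takloo-Bighash on the representations of $G$ distinguished by a character $\chi$ of $H$, for every $A$, every $\chi$ and every $p$. When $F$ is a number field and $\Pi$ is a cuspidal representation of $G$ with cuspidal transfer to $\GL_{2n}$, we give a necessary and sufficient condition, in terms of $L$-functions and local root numbers, for the $(H,\chi)$-period to be non-zero on $\Pi$. We then prove an exact formula for the square of this period, which is Waldspurger's formula when $n=1$.
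\end{abstract}

\maketitle

\section{Introduction}

Consider a quadratic extension $E/F$ of $p$-adic fields with quadratic character $\eta$, and a central simple $F$-algebra $A=\mathcal M_r(D)$ of degree $2n$ containing $E$, where $D$ is a division algebra. Put $G=A^\times$ and let $H$ be the centralizer of $E$ in $G$. A character $\chi$ of $E^\times$ defines a character of $H$ through the reduced norm, and we write $\mu=\chi|_{F^\times}$. Prasad and Takloo-Bighash (\cite[Conjecture 1]{PTB}) predicted that if an irreducible representation $\pi$ of $G$ with generic transfer to $\GL_{2n}(F)$ satisfies $\Hom_H(\pi,\chi)\neq0$, then its Langlands parameter $\phi_\pi$ has the following two properties:
\begin{enumerate}[(i)]
\item $\phi_\pi$ takes values in $\GSp_{2n}(\CC)$, with similitude character $\mu$;
\item $\epsilon(\frac12,\phi_\pi\otimes\Ind_E^F\chi^{-1})=(-1)^r\,\eta(-1)^n\chi(-1)^n$.
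\end{enumerate}
They also predicted that these conditions are sufficient when $\pi$ is essentially square-integrable. For $n=1$ this is the theorem of Tunnell and Saito (\cite{Tun}, \cite{Sai}).

For $\chi=1$ the subject is now well understood. Broussous and Matringe (\cite{BM}) proved multiplicity one and the self-duality of distinguished representations. The conjecture itself follows from works of Xue, S\'echerre, Suzuki and Suzuki--Xue (\cite{Xue}, \cite{Sec}, \cite{Suz}, \cite{SX}), completed for $p=2$ by Matringe (\cite{Mat25}). For general $\chi$ only special cases were available: Steinberg representations (\cite{Cho}), cuspidal representations of level zero of the split group (\cite{CM}), and partial results when $D$ has index at most $2$ (\cite{XY}). The archimedean analogue is due to Suzuki and Tamori (\cite{ST}).

Here we prove the whole conjecture (Theorem \ref{thm PTB}). We obtain the necessity of (i) and (ii) for all irreducible representations, and we classify the distinguished representations with generic transfer. The proof does not use the case $\chi=1$ of the conjecture.

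We also solve the corresponding global problem, which goes back to Guo and Jacquet (\cite{Guo}) and was posed with a character by Xue and Zhang (\cite{XZ}). Let $E/F$ be a quadratic extension of number fields, and let $\Pi$ be a cuspidal representation of $G(\bA)$ with central character $\mu^n$ and cuspidal transfer to $\GL_{2n}$. Theorem \ref{thm global} says that the $(H,\chi)$-period $\cP_\chi$ is non-zero on $\Pi$ if and only if $L(s,\Pi,\wedge^2\otimes\mu^{-1})$ has a pole at $s=1$, the value $L(\frac12,\Pi_E\otimes\chi^{-1})$ is non-zero, and every irreducible summand of a local parameter of $\Pi$ which satisfies (i) also satisfies (ii). In the presence of the pole, Theorem \ref{thm formula} gives the identity
\[\frac{|\cP_\chi(f)|^2}{\langle f,f\rangle}=\frac n2\cdot\frac{\zeta^S_{F,2n}}{(\zeta^S_{E,n})^2}\cdot
\frac{L^S(\frac12,\Pi_E\otimes\chi^{-1})\,\Res_{s=1}L^S(s,\Pi,\wedge^2\otimes\mu^{-1})}{L^S(1,\Pi,\Sym^2\otimes\mu^{-1})}\prod_{v\in S}\alpha_v(f_v).\]
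Here the $\zeta^S$ are products of zeta values and $\alpha_v$ is a regularized integral of a matrix coefficient over $H(F_v)$. For $n=1$ these are the results of Waldspurger (\cite{Wal}). For $\chi=1$ a non-vanishing criterion is due to Matringe, Offen and Yang (\cite{MOY}), and for general $\chi$ parts of it are proved under local hypotheses in \cite{XZ}. We know no earlier formula of this kind for $n>1$, even for $\chi=1$.

Our main tool is the open intertwining period $J_\pi(s)$ of Jacquet, Lapid and Rogawski (\cite{JLR}), on a representation of $\GL_2(A)$ induced from $\pi$. We borrow two ideas from the case $\chi=1$. The first is that the residue of the global intertwining period detects the period of $\Pi$ (\cite{MOY}). The second is that the sign in the local functional equation decides whether $J_\pi(s)$ has a pole (\cite{Mat25}). In \cite{Mat25} this sign is found, for cuspidal representations, from a self-dual globalization and the known direct implication of the conjecture.

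We proceed differently. In Sections \ref{sec local} and \ref{sec FE} we compute the functional equation, sign included, with no self-duality assumption. The starting point is that for characters of $D^\times$ it is the functional equation of Godement and Jacquet, and this is the source of the factor $(-1)^r$. In Section \ref{sec discrete} we treat all discrete series at once. We show that distinguished ones are self-dual up to the twist by $\mu$, by a local deformation argument. We then determine the sign of this self-duality, using a theorem of Beuzart-Plessis and Wan (\cite{BPW}). The local and global theorems are deduced in Sections \ref{sec PTB} and \ref{sec global}. All our fields have characteristic zero.

\section{Notation and preliminaries}

Unless we say that it is a number field, $F$ is a local field of characteristic zero, possibly archimedean, and $\psi$ is a non-trivial character of $F$. We write $a\doteq b$ when $a$ and $b$ differ by a positive constant factor.

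\subsection{Central simple algebras and symmetric pairs}

Let $A=\mathcal M_r(D)$ with $D$ a central division algebra of index $d$. Put $N=rd$, $G=A^\times$ and $e(A)=(-1)^{N-r}$. We allow $N$ to be odd, and write $N=2n$ when it is even. The center of $G$ is $Z$, and $\nu$ is the absolute value of the reduced norm. Characters of $F^\times$ are viewed as characters of $G$ through the reduced norm.

Let $E=F[\delta]$, with $\delta^2=\kappa\in F^\times$, be a quadratic extension of $F$ or $F\times F$. We put $\psi_E(a+b\delta)=\psi(b)$ and $A^E=A\otimes_FE$, and we set $e(A^E)=1$ if $E$ is split. For even $N$ one has $e(A)e(A^E)=(-1)^r$. We fix a \emph{unitary} character $\chi$ of $E^\times$, with conjugate $\chi^c$ over $F$, and put $\mu=\chi|_{F^\times}$.

If $\iota\in A$ satisfies $\iota^2=\kappa$, then $A=B\oplus B^-$, where $B$ commutes and $B^-$ anticommutes with $\iota$. The map $\delta\mapsto\iota$ makes $B$ an $E$-algebra, so $\chi$ defines a character of $H_\iota=B^\times$ through the reduced norm.

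\begin{definition}
We call $\iota$ \emph{balanced} if $\Trd(\iota)=0$, and we then write $H=H_\iota$. A representation $\pi$ of $G$ is \emph{distinguished} if a balanced $\iota$ exists and $\Hom_H(\pi,\chi)\neq0$.
\end{definition}

If $E$ is a field, every $\iota$ is balanced, and one exists exactly when $N$ is even. If $E$ is split, a balanced $\iota$ exists exactly when $r$ is even. Balanced elements are all conjugate.

Suppose $\iota=\diag(\iota_1,\iota_2)$ with both $\iota_i$ balanced, and let $Q$ be the corresponding standard parabolic subgroup. Then $Q\cap H$ is parabolic in $H$, with modulus $\delta_Q^{1/2}$. So for $\lambda_i\in\Hom_{H_{\iota_i}}(\pi_i,\chi)$ the formula
\begin{equation}\label{eq closed}
(\lambda_1*\lambda_2)(\varphi)=\int_{(Q\cap H)\bs H}(\lambda_1\otimes\lambda_2)(\varphi(h))\chi(h)^{-1}dh
\end{equation}
defines an element of $\Hom_H(\pi_1\times\pi_2,\chi)$, where $\times$ is normalized induction. As $QH$ is closed, this element is non-zero when both $\lambda_i$ are.

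\subsection{Representations and local factors}

Representations are smooth. For archimedean $F$ they are Casselman--Wallach representations, tensor products are completed, linear forms are continuous, and \emph{cuspidal} means irreducible with $r=1$. A \emph{discrete series} is an irreducible unitary square-integrable representation. A \emph{segment} is the twist of a discrete series by $\nu^x$, and $x\in\RR$ is its \emph{exponent}. Every segment embeds in a product of cuspidal representations. Let $\Xi$ be the Harish-Chandra function and $\sigma\geq1$ a logarithmic norm on $G/Z$. The coefficients of a discrete series are $O(\Xi\sigma^{-m})$ for every $m$.

The parameter of a segment is that of its Jacquet--Langlands transfer (\cite{DKV}). The parameter of a product of segments is the sum of their parameters, and the parameter of an irreducible representation is that of its standard module. For $\pi$ with parameter $\phi$ and central character $\omega_\pi$, we set
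\[\pi^*=\mu\pi^\vee,\qquad V_0=\phi|_E\otimes\chi^{-1},\qquad V_+=\Sym^2\phi\otimes\mu^{-1},\qquad V_-=\wedge^2\phi\otimes\mu^{-1},\]
and
\begin{align*}
\cL(s,\pi)&=L(s+\tfrac12,V_0)\,\frac{L(2s,V_-)}{L(2s+1,V_+)},\\
\Gamma(s,\pi)&=e(A)e(A^E)\,\omega_\pi(-1)\,\gamma(s+\tfrac12,V_0,\psi_E)\,\frac{\gamma(2s+1,V_-,\psi)}{\gamma(2s,V_+,\psi)}.
\end{align*}

Let $\pi$ be a segment with $\pi\simeq\pi^*$. It is a discrete series, and exactly one of $V_-$ and $V_+$ contains the trivial representation. We call $\pi$ \emph{$\mu$-symplectic} in the first case and \emph{$\mu$-orthogonal} in the second, and we put $t(\pi)=-1$ and $t(\pi)=1$ respectively. We also put $\epsilon(\pi,\chi)=\epsilon(\frac12,V_0,\psi_E)$.

\begin{lemma}\label{lem eps}
One has $\epsilon(\pi,\chi)=1$ if $E$ is split or if $\pi$ is $\mu$-orthogonal. If $\pi$ is $\mu$-symplectic, then
\[\epsilon(\tfrac12,\phi\otimes\Ind_E^F\chi^{-1},\psi)=\eta(-1)^n\chi(-1)^n\epsilon(\pi,\chi).\]
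\end{lemma}
\begin{proof}
If $E$ is split, the two components of $V_0$ are dual and the two components of $\psi_E$ are inverse to each other. If $E$ is a field, the tensor induction of $V_0$ is $V_+\oplus\eta V_-$. So $V_0$ is conjugate-orthogonal when $\pi$ is $\mu$-orthogonal, and such a representation has root number $1$ for any character of $E/F$ (\cite[Proposition 5.2]{GGP}). The last formula follows from inductivity. Indeed the square of the Langlands constant is $\eta(-1)$, we have $\psi\circ\mathrm{tr}_{E/F}=\psi_E(2\delta\,\cdot)$, and $\det V_0=(\chi^c/\chi)^n$ takes the value $\chi(-1)^n$ at $2\delta$.
\end{proof}

Thus, for a $\mu$-symplectic segment, condition (ii) reads $\epsilon(\pi,\chi)=(-1)^r$.

\subsection{Reminder on intertwining operators}

Let $\pi_1$ and $\pi_2$ be products of segments and put $V=\phi_{\pi_1}\otimes\phi_{\pi_2}^\vee$. The standard operator $M(\pi_1,\pi_2):\pi_1\times\pi_2\to\pi_2\times\pi_1$ is defined with a permutation matrix and self-dual measures. It is meromorphic in the twists of the $\pi_i$ by powers of $\nu$. The formula for the Plancherel measure (\cite{Sha90}, \cite[Chapter 2, \S2]{AC}, \cite{AP}, \cite{Art89}) states that
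\begin{equation}\label{eq plancherel}
M(\pi_2,\pi_1)M(\pi_1,\pi_2)\doteq\gamma(1,V,\psi)/\gamma(0,V,\psi),
\end{equation}
with equality when $D=F$. Hence the operators
\[R(\pi_1,\pi_2)=L(1,V)L(0,V)^{-1}M(\pi_1,\pi_2)\]
satisfy $R(\pi_2,\pi_1)R(\pi_1,\pi_2)\doteq1$.

If $\pi_1$ and $\pi_2$ are segments whose exponents differ by less than $1$, then $\pi_1\times\pi_2$ is irreducible (\cite{DKV}, \cite{Tad}, \cite{SpV}), and $R(\pi_1,\pi_2)$ is holomorphic and bijective. Indeed it is holomorphic and non-zero when the first exponent is at least the second, and the preceding relation gives the other case.

The positivity argument in the next lemma is classical, and is essentially due to Olshanski.

\begin{lemma}\label{lem R}
If $\pi$ is a product of segments with exponents in $(-\frac12,\frac12)$, then $R(\pi,\pi)\doteq\omega_\pi(-1)\,\mathrm{Id}$.
\end{lemma}
\begin{proof}
Write $u(x)=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$, $\bar u(x)=\left(\begin{smallmatrix}1&0\\x&1\end{smallmatrix}\right)$ and $w=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ in $\GL_2(A)$. Suppose first that $\pi$ is a segment, which we may assume to be unitary. Then $R(\pi,\pi)$ is a non-zero scalar. Take $\varphi_s\in\nu^s\pi\times\nu^{-s}\pi$ supported in the open cell through $1$, with $\varphi_s(\bar u(y))=\Phi(y)v\otimes v$, where $\Phi\geq0$ and $\Phi(0)=1$. Since $wu(x)=\left(\begin{smallmatrix}-x^{-1}&1\\0&x\end{smallmatrix}\right)\bar u(x^{-1})$, for $s>0$ we have
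\[\langle (M\varphi_s)(1),v\otimes v\rangle=\omega_\pi(-1)\int_G\Phi(y)\nu(y)^{2s}|\langle\pi(y)v,v\rangle|^2d^\times y.\]
The factor $L(s,\phi\otimes\phi^\vee)$ is positive for $s>0$, so letting $s$ tend to $0$ gives the claim.

In general write $\pi=\Delta_1\times\dots\times\Delta_k$. The permutation which exchanges the two copies of $\pi$ is conjugate to $(1\,2)(3\,4)\cdots(2k-1\ 2k)$. The operators $R(\Delta_i,\Delta_j)$ are holomorphic and satisfy the relations of the symmetric group up to positive constants. So $R(\pi,\pi)$ is conjugate to a positive multiple of $\prod_iR(\Delta_i,\Delta_i)$.
\end{proof}

\subsection{Distinction of induced representations}

Suppose here that $F$ is $p$-adic and that $E$ is a field. As in \cite[\S5.2]{BM}, we write $\Delta=[\Delta_1,\dots,\Delta_k]$ when a segment is cut into consecutive, possibly empty, pieces with decreasing exponents. The non-zero Jacquet modules of $\Delta$ are the corresponding representations $\Delta_1\otimes\dots\otimes\Delta_k$.

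\begin{proposition}\label{prop mackey}
The $H$-orbits on the flag variety of $G$ of type $(r_1,\dots,r_k)$ are indexed by the symmetric matrices $(r_{ij})$ of non-negative integers with row sums $r_i$ and with every $r_{ii}d$ even. Suppose that the subquotient of a product of segments $\Delta_1\times\dots\times\Delta_k$ attached to $(r_{ij})$ carries a non-zero $(H,\chi)$-equivariant form. Then $\Delta_i=[\Delta_{i1},\dots,\Delta_{ik}]$, where $\Delta_{ij}$ is a segment of $\GL_{r_{ij}}(D)$, each non-empty $\Delta_{ii}$ is distinguished, and $\Delta_{ji}\simeq\Delta_{ij}^*$ for $i\neq j$.
\end{proposition}

This is the geometric lemma of \cite{Off} and \cite{Cho}, in the form given in \cite[\S5.3]{BM} for $\chi=1$. Stabilizers and modulus characters do not depend on $\chi$. It therefore suffices to note that $\chi$ is trivial on unipotent subgroups, and restricts to $\mu$ on the factor $\GL_{r_{ij}}(D)$, $i<j$, of a stabilizer.

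\section{Local intertwining periods}\label{sec local}

\subsection{The doubled pair and its orbits}\label{sec orbits}

Let $\tG=\GL_2(A)$, with upper triangular parabolic subgroup $P$ and opposite unipotent radical $\bar U=\bar u(A)$. We embed $A^E$ in $\mathcal M_2(A)$ by $a+b\delta\mapsto\left(\begin{smallmatrix}a&\kappa b\\b&a\end{smallmatrix}\right)$. Then $\tH=(A^E)^\times$ is the centralizer of the balanced element $\delta$, and $P\cap\tH=G$.

The space $P\bs\tG$ is the set of $r$-dimensional subspaces $W$ of the space of rows $X=D^{2r}$. Put $W_0=W\cap W\delta$, and choose decompositions
\[W=W_0\oplus W_1,\qquad X=W_0\oplus(W_1\oplus W_1\delta)\oplus W_2\]
with $W_2$ stable under $\delta$. They show that the $\tH$-orbit of $W$ is determined by the $D\otimes E$-module $W_0$. The open orbit $P\tH$ corresponds to $W_0=0$, and the orbits with $W_1=0$ are closed. We will use two more properties.
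\begin{enumerate}[(O1)]
\item Let $U_W$ be the unipotent radical of the stabilizer in $\tH$ of the flag $W_0\subset W+W\delta$. It is normal in the stabilizer of $W$. Its image in $\GL(W)\times\GL(X/W)$ is the whole unipotent radical of the stabilizer of $W_0$ and $(W+W\delta)/W$. The stabilizer of $W$ also contains $\GL(W_1)$, which acts diagonally on $W/W_0$ and $(W+W\delta)/W$.
\item If $\kappa$ is a square in $A$, then $W$ has a $\delta$-stable complement. Indeed $\kappa$ then has a square root $j$ in $\mathrm{End}(W_1)$, since $\dim W_1$ is even when $D\otimes E$ is a division algebra, and one takes $W_2\oplus\{xj+x\delta:\ x\in W_1\}$.
\end{enumerate}

For $\iota\in A$ with $\iota^2=\kappa$, put $\xi=\xi_\iota=\bar u(-(2\iota)^{-1})u(\iota)$. Then $\xi\delta\xi^{-1}=\diag(\iota,-\iota)$, so $\xi\tH\xi^{-1}$ is the group of units of $\left(\begin{smallmatrix}B&B^-\\B^-&B\end{smallmatrix}\right)$. The open set $P\bar U\xi$ consists of the complements of the $\delta$-stable space $(D^r\oplus0)\xi$. If $\kappa$ is a square in $A$, it follows from (O2) that the sets $P\bar U\xi_\iota h$, for varying $\iota$ and $h\in\tH$, cover $\tG$.

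\subsection{Intertwining periods and zeta integrals}

Let $\pi$ be a product of segments and let $\ell:\pi\otimes\pi^*\to\mu$ be the canonical pairing. Put $I(\pi,s)=\nu^s\pi\times\nu^{-s}\pi^*$ and $M_\pi(s)=M(\nu^s\pi,\nu^{-s}\pi^*)$. A \emph{section} is a holomorphic family $\varphi_s\in I(\pi,s)$. We set
\[J_\pi(s)\varphi_s=\int_{G\bs\tH}\ell(\varphi_s(h))\chi(h)^{-1}dh.\]

Write $h=u(y)\diag(m_1,m_2)k$ with $k$ in a maximal compact subgroup. Then $x=m_2^{-1}m_1$ is the lower left block of $k\delta k^{-1}$, so \emph{$x$ stays in a compact subset of $A$}. Moreover
\begin{equation}\label{eq bound}
|\ell(\varphi_s(h))|=\nu(x)^{\re s+N/2}\,\big|\ell\big((\pi(x)\otimes1)\varphi_s(k)\big)\big|.
\end{equation}
On bounded subsets of $A$, coefficients are dominated by a power of $\nu^{-1}$. The function $\nu(x)^N$ is integrable on $G\bs\tH$, because $P\bs\tG$ is compact. So the integral converges absolutely for $\re s$ large. On sections supported in the open orbit it is entire, and it is non-zero for every $s$.

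\begin{lemma}\label{lem zeta}
Let $\varphi_s$ be supported in $P\bar U\xi_\iota$, and for $b\in B$ put
\[\Phi_s(b)=\int_{B^-}\varphi_s\big(\bar u((2\iota)^{-1}b+y)\xi_\iota\big)dy.\]
Then, for compatible measures,
\[J_\pi(s)\varphi_s=\int_B\ell\big((\pi(b)\otimes1)\Phi_s(b)\big)\chi(b)^{-1}\nu(b)^{s-N/2}db.\]
If $\kappa$ is a square in $A$, every section is a finite sum of $\tH$-translates of sections of this kind.
\end{lemma}
\begin{proof}
The left side is the integral over $P\bs\tG$ of the density $\Psi(ph)=\delta_P(p)\ell(\varphi_s(h))\chi(h)^{-1}$, and we compute it on $\bar U\xi$. For $g=\bar u((2\iota)^{-1}b+y)\xi$ with $b$ invertible, one has $\diag(b,1)g=u(\iota)h$, where $h=\xi^{-1}\diag(b,1)\bar u(y)\xi$ lies in $\tH$ and $\chi(h)=\chi(b)$. Hence
\[\Psi(g)=\nu(b)^{s-N/2}\ell\big((\pi(b)\otimes1)\varphi_s(g)\big)\chi(b)^{-1}.\]
The last assertion follows from a partition of unity.
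\end{proof}

\begin{corollary}\label{cor cusp}
If $\pi$ is cuspidal, $J_\pi(s)$ is meromorphic, jointly in $s$ and in the unramified twists of $\chi$.
\end{corollary}
\begin{proof}
The coefficients of $\pi$ have compact support modulo $Z$. So the integrals of Lemma \ref{lem zeta} are Tate integrals over $Z$, followed by an integration over a compact set. If $\kappa$ is not a square in $A$, the lower left block of $k\delta k^{-1}$ never vanishes. Then (\ref{eq bound}) is zero unless $x$ lies in a compact subset of $G$, and the integrand has compact support on $G\bs\tH$.
\end{proof}

\subsection{Multiplicativity and the case of characters}

The next lemma is of a kind familiar from \cite{JLR} and \cite{Mat21}.

\begin{lemma}\label{lem mult}
If $\pi=\pi_1\times\pi_2$, then for $\re s$ large
\[J_\pi(s)=\big(J_{\pi_1}(s)*J_{\pi_2}(s)\big)\circ\big(1\times M(\nu^s\pi_2,\nu^{-s}\pi_1^*)\times1\big).\]
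Here $\tH$ is identified with the centralizer of $\diag(\delta,\delta)$ by exchanging the second and third of the four blocks.
\end{lemma}
\begin{proof}
Let $Q=LU$ be the parabolic subgroup of $G$ from which $\pi$ is induced, and let $Q^E=L^EU^E$ be the corresponding parabolic subgroup of $\tH$. The pairing $\ell$ is an integral over $Q\bs G$. So $J_\pi(s)$ is an integral over $Q\bs\tH$, absolutely convergent by the argument following (\ref{eq bound}). We integrate successively over $U\bs U^E$, $L\bs L^E$ and $Q^E\bs\tH$.

The first quotient is represented by the elements $1+\left(\begin{smallmatrix}0&y\\0&0\end{smallmatrix}\right)\delta$. Such an element is the product of two commuting unipotent matrices, with entries $\kappa y$ in the block $(1,4)$ and $y$ in the block $(3,2)$. The first of these acts trivially on the left, so the integral over $y$ is the stated intertwining operator. The second integration gives $J_{\pi_1}(s)\otimes J_{\pi_2}(s)$, and the third is (\ref{eq closed}).
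\end{proof}

We say that $\pi$ \emph{satisfies the functional equation with constant $C>0$} if $J_\pi$ and $J_{\pi^*}$ are meromorphic and
\begin{equation}\label{eq FE}
J_{\pi^*}(-s)\circ M_\pi(s)=C\,\Gamma(s,\pi)\,J_\pi(s).
\end{equation}
This property is unchanged if we twist $\pi$ by a power of $\nu$, or $\chi$ by a power of $|\cdot|_E$. It does not depend on $\psi$ or $\delta$ either. Replacing $\psi$ by $\psi(a\,\cdot)$ multiplies both $M_\pi$ and $\Gamma$ by $|a|^{N^2/2}$. Replacing $\delta$ by $a\delta$ conjugates $\tH$ by $\diag(a,1)$, and multiplies both $\Gamma$ and the ratio of the two linear forms by $(\omega_\pi^{-2}\mu^N)(a)|a|^{-2Ns}$.

\begin{lemma}\label{lem char}
If $A=D$ and $\pi$ is given by a character $\alpha$ of $F^\times$, then $\pi$ satisfies the functional equation with $C=1$.
\end{lemma}
\begin{proof}
We absorb $s$ in $\alpha$. Put $\theta=(\alpha\circ N_{E/F})\chi^{-1}$ and $\beta=\theta|_{F^\times}=\alpha^2\mu^{-1}$. Let $a_i=\frac{N+1}2-i$ and $\gamma_N(z,\beta,\psi)=\prod_{i=1}^N\gamma(z+a_i,\beta,\psi)$. By \cite{GJ}, the integrals $Z_A(\Phi,z,\beta)=\int_G\Phi\,\beta\,\nu^{z+(N-1)/2}d^\times t$ satisfy
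\[Z_A(\widehat\Phi,1-z,\beta^{-1})=e(A)\gamma_N(z,\beta,\psi)Z_A(\Phi,z,\beta).\]
The same holds for $A^E$ and $\psi_E$.

Identify $A^2$ with $A^E$ by $(x,y)\mapsto x\delta+y$. Every element of $I(\pi,0)$ has the form
\[\varphi(g)=(\alpha\nu^{N/2})(g)\int_G\Phi((0,t)g)\,(\beta\nu^N)(t)\,d^\times t\]
for a Schwartz function $\Phi$. Unfolding gives $J_\pi\varphi=Z_{A^E}(\Phi,\frac12,\theta)$.

Since $(0,t)wu(x)=(t,tx)$, we also have
\[(M_\pi\varphi)(1)=\omega_\pi(-1)Z_A(\Phi_1,\tfrac{1-N}2,\beta),\qquad\Phi_1(t)=\int_A\Phi(t,y)dy.\]
The Fourier transform of $\Phi_1$ is the restriction to $A$ of the $\psi_E$-Fourier transform $\widehat\Phi$ of $\Phi$. Applying the functional equation for $A$ to the right translates of $\Phi$, we get for $h\in\tH$
\[(M_\pi\varphi)(h)=\frac{e(A)\omega_\pi(-1)}{\gamma_N(\frac{1-N}2,\beta,\psi)}\,(\alpha\nu^{-N/2})(h)\int_G\widehat\Phi(h^{-1}t)\,(\beta^{-1}\nu^N)(t)\,d^\times t.\]
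Unfolding again, in the range where $J_{\pi^*}$ converges, we find
\[J_{\pi^*}M_\pi\varphi=\frac{e(A)\omega_\pi(-1)}{\gamma_N(\frac{1-N}2,\beta,\psi)}Z_{A^E}(\widehat\Phi,\tfrac12,\theta^{-1})
=e(A)e(A^E)\omega_\pi(-1)\frac{\gamma_N(\frac12,\theta,\psi_E)}{\gamma_N(\frac{1-N}2,\beta,\psi)}J_\pi\varphi.\]
The last factor is $\Gamma(0,\pi)$. Indeed $1+a_j=a_{j-1}$, so that
\[\frac{\prod_{i<j}\gamma(1+a_i+a_j,\beta,\psi)}{\prod_{i\leq j}\gamma(a_i+a_j,\beta,\psi)}=\prod_i\gamma(a_i+a_N,\beta,\psi)^{-1}.\qedhere\]
\end{proof}

\begin{lemma}\label{lem heredity}
\begin{enumerate}
\item If $\pi_1$ and $\pi_2$ satisfy the functional equation, so does $\pi_1\times\pi_2$. When $D=F$ the constants multiply.
\item If a segment $\pi$ embeds in a product $\pi_0$ of cuspidal representations which satisfies the functional equation, then $\pi$ satisfies it with the same constant.
\end{enumerate}
\end{lemma}
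\begin{proof}
(1) We omit $s$. The operator $M_{\pi_1\times\pi_2}$ is the composite of $M(\pi_2,\pi_1^*)$, then $M_{\pi_1}\times M_{\pi_2}$, then $M(\pi_1,\pi_2^*)$. By Lemma \ref{lem mult}, the form $J_{\pi_1^*\times\pi_2^*}$ begins with $M(\pi_2^*,\pi_1)$. So the factor attached to $\pi_1\times\pi_2$ is the product of the factors attached to $\pi_1$ and $\pi_2$ and of the scalar $M(\pi_2^*,\pi_1)M(\pi_1,\pi_2^*)$. By (\ref{eq plancherel}), this scalar is the contribution to $\Gamma$ of the summand $\phi_{\pi_1}\otimes\phi_{\pi_2}\otimes\mu^{-1}$ of $V_+$ and of $V_-$.

(2) The representation $\nu^s\pi\times\nu^{-s}\pi_0^*$ embeds in $I(\pi_0,s)$ and maps onto $I(\pi,s)$. Both maps are compatible with $J$ and $M$, and the same holds with the two factors exchanged. It remains to see that $\Gamma(s,\pi)=\Gamma(s,\pi_0)$. For $p$-adic $F$, gamma factors do not depend on the monodromy operator. For archimedean $F$ only $\GL_2(\RR)$ is concerned. There $V_-$ is the character $\omega_\pi\mu^{-1}$, and the gamma factors of $V_0$ and $V_+\oplus V_-$ are those of Rankin--Selberg, which are multiplicative.
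\end{proof}

\begin{lemma}\label{lem unram}
Suppose that $F$ is $p$-adic with $p$ odd, that $D=F$, that $\kappa$ is a unit, and that $\psi$, $\chi$ and the principal series $\pi$ are unramified. Give volume $1$ to the groups of integral points. Then $J_\pi(s)$ takes the value $\cL(s,\pi)$ on the spherical section with $\ell(\varphi_s(1))=1$.
\end{lemma}
\begin{proof}
For $N=1$, take for $\Phi$ the characteristic function of the integers of $E$ in the proof of Lemma \ref{lem char}. Then $\varphi_s(1)=L(2s+1,V_+)$ and $J_\pi(s)\varphi_s=L(s+\frac12,V_0)$. The general case follows from Lemma \ref{lem mult} and the Gindikin--Karpelevich formula.
\end{proof}

\section{Eisenstein series and the functional equation}\label{sec FE}

\subsection{Periods of truncated Eisenstein series}\label{sec eis}

In this paragraph $E/F$ is a quadratic extension of number fields, $\psi$ is a character of $\bA/F$ and $\chi$ is a unitary Hecke character of $E$. After twisting, we assume that $\chi$ and all central characters are trivial on the diagonal subgroup $\RR_{>0}$ of the archimedean ideles. For a group $K$ containing $Z$ we put $[K]=Z(\bA)K(F)\bs K(\bA)$. The letter $S$ denotes a sufficiently large finite set of places.

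We use Tamagawa measures. Thus the measure on $G(\bA)$ is given at the places of $S$ by an invariant rational differential form, and the maximal compact subgroup outside $S$ has volume $1/\zeta^S_{F,N}$, where
\[\zeta^S_{F,N}=\Res_{s=1}\zeta_F^S(s)\cdot\zeta_F^S(2)\cdots\zeta_F^S(N).\]
For $\tH$ and $H$ the corresponding volumes are $1/\zeta^S_{E,N}$ and $1/\zeta^S_{E,n}$.

Let $\Pi_1$ and $\Pi_2$ be cuspidal representations of $G(\bA)$ with $\omega_{\Pi_1}\omega_{\Pi_2}=\mu^N$. For $g=u(y)\diag(m_1,m_2)k$ put $\hgt(g)=\log\nu(m_2^{-1}m_1)$. Let $\varphi\in\Pi_1\times\Pi_2$ be finite under the maximal compact subgroup. Put $\varphi_s=e^{s\hgt}\varphi$, and let $\mathcal E(\varphi,s)$ and $M(s)\varphi$ be the associated Eisenstein series and intertwining operator (\cite{MW}). We define $J(\varphi,s)$ as in the local case, using the form
\[\ell(f_1\otimes f_2)=\int_{[G]}f_1f_2\,\mu^{-1},\]
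which is zero unless $\Pi_2=\Pi_1^*$.

Suppose that $A$ contains a square root $\iota$ of $\kappa$ and that $\omega_{\Pi_1}=\mu^n$. We then put $H'=\xi\tH\xi^{-1}$ and
\[\cP_\chi(f)=\int_{[H]}f\chi^{-1},\qquad Y(\varphi)=\int_{(P\cap H')(\bA)\bs H'(\bA)}(\cP_\chi\otimes\cP_{\chi^c})(\varphi(h\xi))\chi(h)^{-1}dh.\]
In all other cases we put $Y=0$. The following identity is the twisted form of a Maass--Selberg relation of \cite{MOY}.

\begin{proposition}\label{prop MS}
Let $\Lambda^T$ be Arthur's truncation operator. For $T$ large,
\[\int_{[\tH]}\Lambda^T\mathcal E(\varphi,s)(h)\chi(h)^{-1}dh=J(\varphi,s)+\frac{e^{sT}Y(\varphi)-e^{-sT}Y(M(s)\varphi)}{Ns}.\]
In particular $J(\varphi,s)$ is meromorphic, and $J(M(s)\varphi,-s)=J(\varphi,s)$.
\end{proposition}
\begin{proof}
The left side is meromorphic, because $\Lambda^T\mathcal E$ is rapidly decreasing (\cite{Art80}). For $\re s$ large, $\Lambda^T\mathcal E(\varphi,s)$ is the sum over $P(F)\bs\tG(F)$ of the translates of
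\[\varphi_s^T=\varphi_s\mathbf 1_{\hgt\leq T}-(M(s)\varphi)_{-s}\mathbf 1_{\hgt>T}.\]
Fix $a$ such that the Eisenstein series attached to $e^{a\hgt}$ converges; this series has moderate growth. Given $m$, the rapid decay of cusp forms shows that $\varphi_s^T(g)=O(\|g\|^{-m}e^{a\hgt(g)})$ for $\re s$ large, where $\|\cdot\|$ is a height on $[\tG]$. So the sum of absolute values is bounded. As $[\tH]$ has finite volume, we may unfold along the $\tH(F)$-orbits, which are described as in \S\ref{sec orbits}.

An orbit with $0\neq W_0\neq W$ contributes zero, since by (O1) the inner integral over $U_W(F)\bs U_W(\bA)$ is a constant term of a cusp form. The function $\hgt$ is bounded above on $\tH(\bA)$, by the remark preceding (\ref{eq bound}). So for $T$ large the open orbit contributes $J(\varphi,s)$.

An orbit with $W_1=0$ exists only if $\iota$ exists. It is then unique and represented by $\xi$, and $P\cap H'=(H\times H)u(B^-)$ has modulus $\delta_P^{1/2}$. We first integrate over the elements $\diag(z,1)$ with $z\in F^\times\bs\bA^\times$, which shift $\hgt$ by $N\log|z|$. This gives zero unless $\omega_{\Pi_1}=\mu^n$, and in that case it gives the two terms in $Y$.

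The last assertion follows from $\mathcal E(M(s)\varphi,-s)=\mathcal E(\varphi,s)$ and $M(-s)M(s)=1$.
\end{proof}

Now let $\Pi$ be a cuspidal representation of $G(\bA)$ whose Jacquet--Langlands transfer $\Pi'$ is cuspidal. Each $\Pi_v$ is then a product of segments with exponents in $(-\frac12,\frac12)$, and has the same parameter as $\Pi'_v$ (\cite{Bad}, \cite{BR}). We form the Euler products
\[L(s,V_0)=L(s,\Pi_E\otimes\chi^{-1}),\qquad L(s,V_-)=L(s,\Pi,\wedge^2\otimes\mu^{-1}),\]
and similarly $L(s,V_+)$ and $\cL(s,\Pi)$. For $V=V_0$, $V_+$ or $V_-$ the function $L(s,V)$ is meromorphic, and
\begin{equation}\label{eq global FE}
L^S(s,V)=L^S(1-s,V^\vee)\prod_{v\in S}\gamma(s,V_v).
\end{equation}
For $V_0$ this follows from base change (\cite{AC}). For $V_\pm$ it follows from \cite{Sha90}, because Shahidi's twisted symmetric and exterior square factors are those of the parameter (\cite{She}). If $\Pi_1=\Pi$, $\Pi_2=\Pi^*$ and $\varphi$ is factorizable, Lemma \ref{lem unram} gives
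\begin{equation}\label{eq euler}
J(\varphi,s)=\frac{\zeta^S_{F,N}}{\zeta^S_{E,N}}\,\cL^S(s,\Pi)\prod_{v\in S}J_{\Pi_v}(s)\varphi_{v,s}.
\end{equation}

\subsection{The local functional equation}

For $\chi=1$ and up to an undetermined complex constant, equations of the following kind appear in \cite{SX} and \cite{MOY}.

\begin{theorem}\label{thm FE}
Over any local field of characteristic zero, every product of segments satisfies the functional equation (\ref{eq FE}). If $\pi$ is cuspidal or $D=F$, then $C=1$.
\end{theorem}
\begin{proof}
By Lemma \ref{lem heredity}, it suffices to treat a unitary cuspidal $\pi$ and to show that $C=1$. Lemmas \ref{lem char} and \ref{lem heredity} already give $C=1$ for characters of division algebras, for principal series of split groups, and for all products of segments of split archimedean groups. We call these the known cases.

Let $\Pi$ be global as above. Combine Proposition \ref{prop MS} with (\ref{eq global FE}), (\ref{eq euler}) and the Gindikin--Karpelevich formula. Since $\prod_ve(A_v)e(A_v^{E_v})\omega_{\Pi_v}(-1)=1$, we obtain
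\[\bigotimes_{v\in S}J_{\Pi_v^*}(-s)\circ M_{\Pi_v}(s)=\bigotimes_{v\in S}\Gamma(s,\Pi_v)J_{\Pi_v}(s).\]
So if the functional equation holds with $C=1$ at all places but one, it also holds with $C=1$ at the remaining place. If that place is archimedean, we pass to all smooth vectors by continuity.

We now realize our local data at a place $v_0$ of a quadratic extension of number fields, with at least one archimedean place other than $v_0$. The components at $v_0$ of unitary Hecke characters are dense in the unitary dual of $E_{v_0}^\times$, because this group injects into the idele class group. By Corollary \ref{cor cusp}, we may therefore assume that $\chi$ is such a component.

Suppose first that $D=F$. The usual argument with Poincar\'e series (\cite[Appendice 1]{Hen}, \cite[Proposition 5.1]{Sha90}) gives a cuspidal representation $\Pi$ of $\GL_N(\bA)$ such that $\Pi_{v_0}$ is an unramified twist of $\pi$ and $\Pi$ is unramified at the other finite places. All the places $v\neq v_0$ are known cases, whatever $E_v$ and $\chi_v$ may be.

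In general, choose a global algebra which is the given one at $v_0$, has invariant $1/N$ at some other finite places, and is split elsewhere. Choose also a finite place $v_1\neq v_0$ where it is split. We form a Poincar\'e series from the following test function. At $v_0$ and $v_1$ it is a cuspidal coefficient multiplied by a compactly supported function of $\nu$. At the other finite places it is the characteristic function of a maximal compact subgroup. At the remaining archimedean places it has very small support, so that the series does not vanish at $1$. We obtain a cuspidal $\Pi$ such that $\Pi_{v_0}$ is an unramified twist of $\pi$, such that $\Pi_{v_1}$ is cuspidal, and such that all the other components are known cases. The transfer of $\Pi$ is cuspidal because of $v_1$, and the place $v_1$ was treated in the previous paragraph.
\end{proof}

\section{Discrete series and self-duality}\label{sec discrete}

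In this section $F$ is local, $E$ may be split, and $\pi$ is a discrete series of $G$. We denote by $k(\pi)\geq0$ the order of the pole of $J_\pi(s)$ at $s=0$.

\subsection{The pole at the origin}

For $p$-adic fields, the first part of the next lemma is an instance of the criterion of \cite{GO}.

\begin{lemma}\label{lem integrable}
Let $m$ be large. If $\iota$ is balanced, then $\Xi\sigma^{-m}$ is integrable on $H/Z$. If $\iota$ is not balanced, then $\Xi\sigma^{-m}\nu^{-N/2}$ is locally integrable on $B$.
\end{lemma}
\begin{proof}
By the Cartan decomposition, it suffices to integrate over a maximal split torus of $H_\iota$. We diagonalize this torus and $\iota$ simultaneously over an algebraic closure. Let $\varepsilon_i\sqrt\kappa$, with $\varepsilon_i=\pm1$, be the eigenvalues of $\iota$, let $t_i$ be those of an element $t$ of the torus, and put $x_i=-\log|t_i|$. The sums below run over ordered pairs $(i,j)$.

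The density of the additive measure of $B$ is dominated by $\exp(-\sum_{\varepsilon_i=\varepsilon_j}\min(x_i,x_j))$. Up to a power of $\sigma$, the function $\Xi\nu^{-N/2}$ is dominated by $\exp(\frac12\sum\min(x_i,x_j))$. The product of the two bounds is $e^{-q(x)/2}$, where
\[q(x)=\sum\varepsilon_i\varepsilon_j\min(x_i,x_j)=\Big(\sum_i\varepsilon_i\Big)^2x_{\min}+\int_{x_{\min}}^\infty\Big(\sum_{x_i>y}\varepsilon_i\Big)^2dy.\]
Moreover $\sigma(t)$ is comparable to $1+x_{\max}-x_{\min}$. If $\iota$ is balanced, then $q\geq0$ and $\nu^{-N/2}db$ is a Haar measure on $H$, which gives the first claim. Otherwise $\sum\varepsilon_i\neq0$, and $x_{\min}$ is bounded below on compact subsets of $B$, which gives the second.
\end{proof}

\begin{proposition}\label{prop pole}
The family $J_\pi(s)$ is holomorphic for $\re s>0$, and $k(\pi)\leq1$. One has $k(\pi)=1$ if and only if a balanced $\iota$ exists, $\omega_\pi=\mu^n$, and $\int_{H/Z}f\chi^{-1}\neq0$ for some coefficient $f$ of $\pi$.
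\end{proposition}
\begin{proof}
Suppose that $\kappa$ is a square in $A$, so that we only have to study the integrals of Lemma \ref{lem zeta}. If $\iota$ is not balanced, they converge for $\re s\geq0$ and remain bounded as $s\to0^+$, by Lemma \ref{lem integrable}. If $\iota$ is balanced, they are equal to
\[\int_{H/Z}\ell\Big((\pi(h)\otimes1)\int_Z\Phi_s(zh)(\omega_\pi\mu^{-n})(z)\nu(zh)^sdz\Big)\chi(h)^{-1}dh.\]
The inner integral is $O(1/\re s)$ uniformly in $h$, since $\nu$ is bounded on the support of $\Phi_s$. As $s\to0^+$, its product with $s$ tends to a fixed positive multiple of $\Phi_0(0)$ if $\omega_\pi=\mu^n$, and to $0$ otherwise. We conclude by dominated convergence.

Otherwise $E$ is a field and $N$ is odd. If $F$ is archimedean then $N=1$ and $J_\pi$ is entire. If $F$ is $p$-adic, suppose that $J_\pi$ has a pole at a point $s$ with $\re s\geq0$. Its leading term vanishes on the sections supported in the open orbit. So Proposition \ref{prop mackey} applies to $I(\pi,s)$ with $r_{11}>0$. As $r_{11}d$ is even, $\Delta_{11}$ is a proper initial piece of $\nu^s\pi$, and has positive exponent. But a distinguished segment has unitary central character.
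\end{proof}

The proof of the next result follows an argument of C. Zhang (\cite{Zha}).

\begin{proposition}\label{prop dist}
Let $F$ be $p$-adic. Then $k(\pi)=1$ if and only if $\pi$ is distinguished. In this case $\pi$ embeds in $L^2(H\bs G,\chi)$.
\end{proposition}
\begin{proof}
If $k(\pi)=1$, Proposition \ref{prop pole} provides an equivariant form. Conversely take $\lambda\neq0$ in $\Hom_H(\pi,\chi)$ and $v\in\pi$. By the polar decomposition (\cite{BO}), $G=H\mathcal T\Omega$, where $\Omega$ is compact and $\mathcal T$ is a finite union of lattices in split tori which are inverted by conjugation by $\iota$.

Let $K$ be a small compact open subgroup fixing $\pi(\Omega)v$. For $a\in\mathcal T$, let $Q_a$ be the parabolic subgroup of the elements $g$ such that $a^{-j}ga^j$ is bounded for $j\geq0$. It is opposite to its conjugate by $\iota$, so $HQ_a$ is open. Only finitely many $Q_a$ occur. Hence there is a compact open subgroup $K'$ such that
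\[K'a\subset\ker(\chi|_H)\,aK\qquad\text{for all }a\in\mathcal T.\]
So on $\mathcal T\Omega$ the function $\lambda(\pi(g)v)$ agrees with a smooth coefficient, and is $O(\Xi\sigma^{-m})$ for every $m$. The volume of $H\bs Ha\Omega$ is dominated by that of $K'a\Omega$, hence by $\Xi(a)^{-2}$ times a power of $\sigma(a)$. This proves that $\lambda(\pi(g)v)$ is square-integrable on $H\bs G$.

The same inclusion and the estimate $\int_{K'}\Xi(hka)dk=O(\Xi(h)\Xi(a))$ give, for $m$ large,
\[\int_{H/Z}(\Xi\sigma^{-m})(ha)dh\doteq\int_{H/Z}\int_{K'}(\Xi\sigma^{-m})(hka)\,dk\,dh=O(\Xi(a)\sigma(a)^m).\]
Therefore, for $v'\in\pi$ and $v^\vee\in\pi^\vee$, the integral
\[\int_{G/Z}\langle\pi(g^{-1})v',v^\vee\rangle\,\lambda(\pi(g)v)\,dg\]
converges absolutely. In it we may replace $\lambda$ by its average over a compact open subgroup fixing $v'$. By Schur orthogonality, the integral is then a non-zero multiple of $\lambda(v')\langle v,v^\vee\rangle$. Integrating first over $H/Z$, we see that some coefficient has a non-zero integral against $\chi^{-1}$.
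\end{proof}

\subsection{Self-duality}

For $\chi=1$ the next statement is proved in \cite{BM} by a globalization. Our argument is local.

\begin{proposition}\label{prop selfdual}
If $k(\pi)=1$, then $N$ is even and $\pi\simeq\pi^*$.
\end{proposition}
\begin{proof}
By Proposition \ref{prop pole}, $N$ is even and $\omega_\pi=\mu^n$. This suffices for archimedean $F$, where $N=2$. Let $F$ be $p$-adic, and suppose that $\pi\not\simeq\pi^*$.

Realize the representations $I_s=\nu^s\pi\times\nu^{-s}\pi$ on a fixed space, and let $I_\varepsilon=I_0+\varepsilon I'$ be the resulting representation over $\CC[\varepsilon]/(\varepsilon^2)$. By Lemma \ref{lem R}, the operator $R(\nu^s\pi,\nu^{-s}\pi)$ is a non-zero multiple of $1+sR_1+\cdots$. It intertwines $I_s$ with $I_{-s}$, so $2I'(g)=I_0(g)R_1-R_1I_0(g)$. Hence $1+\varepsilon R_1/2$ is an isomorphism from $I_\varepsilon$ to $I_0\oplus\varepsilon I_0$. By (\ref{eq closed}), $I_0=\pi\times\pi$ is distinguished. So \emph{some $(\tH,\chi)$-equivariant $\CC$-linear form on $I_\varepsilon$ is non-zero on $\varepsilon I_\varepsilon$.} We contradict this by filtering $I_\varepsilon$ along the orbits of \S\ref{sec orbits}.

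The cuspidal support of $\pi$ consists of real twists of a unitary cuspidal representation $\rho$, and $\rho\not\simeq\rho^*$. Consider an orbit with $W_1\neq0$. By Frobenius reciprocity and (O1), an equivariant form on the corresponding subquotient gives a pairing between two pieces of the segment $\pi$, on which $\GL(W_1)$ acts by $\mu\nu^x$ with $x$ real. Such a pairing is zero, since $\rho^*$ is not a real twist of $\rho$.

So every equivariant form on $I_\varepsilon$ comes from the orbits with $W_1=0$. For each of them it is given by a form $\lambda$ on $\nu^\varepsilon\pi\otimes\nu^{-\varepsilon}\pi$ which is an eigenvector for the stabilizer of $W$. This stabilizer contains the element which acts by a uniformizer on $W$ and trivially on $W_2$. That element acts on $\nu^\varepsilon\pi\otimes\nu^{-\varepsilon}\pi$ by $a(1+b\varepsilon)$ with $ab\neq0$. As $\varepsilon$ is nilpotent, we get $\lambda\circ\varepsilon=0$, which is the desired contradiction.
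\end{proof}

\subsection{The parity of the pole}

Assume now that $N=2n$ and $\pi\simeq\pi^*$. There is a non-zero $G$-equivariant pairing $b:\pi\otimes\pi\to\mu$, unique up to a scalar. We define $c(\pi)=\pm1$ by $b(v',v)=c(\pi)b(v,v')$. The signs $c(\pi)$ and $t(\pi)$ depend on $\mu$, but not otherwise on $E$ and $\chi$.

\begin{proposition}\label{prop parity}
One has $(-1)^{k(\pi)}=(-1)^r\mu(-1)^n\,c(\pi)\,t(\pi)\,\epsilon(\pi,\chi)$.
\end{proposition}
\begin{proof}
Identify $\pi^*$ with $\pi$ by means of $b$. Then $J_{\pi^*}=c(\pi)J_\pi$, and Lemma \ref{lem R} gives $\lim_{s\to0}sM_\pi(s)\doteq\omega_\pi(-1)$. Comparing leading terms in (\ref{eq FE}), we get
\[(-1)^{k(\pi)}c(\pi)\omega_\pi(-1)\doteq\lim_{s\to0}s\,\Gamma(s,\pi).\]
As $V_0$ is tempered and conjugate self-dual, $\gamma(\frac12,V_0,\psi_E)=\epsilon(\pi,\chi)$. As $V_-$ is self-dual and $V_+\oplus V_-=\phi\otimes\phi^\vee$, we have
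\[\frac{\gamma(2s+1,V_-,\psi)}{\gamma(2s,V_+,\psi)}=\det V_-(-1)\cdot\frac{\gamma(2s,V_-,\psi)}{\gamma(-2s,V_-,\psi)}\cdot\frac1{\gamma(2s,\phi\otimes\phi^\vee,\psi)}.\]
The first factor is $\omega_\pi(-1)\mu(-1)^n$, and the second tends to $t(\pi)$. Finally $\epsilon(\frac12,\phi\otimes\phi^\vee,\psi)=\omega_\pi(-1)^{N-1}$, by \cite{BH} in the $p$-adic case and by inspection in the archimedean case. So $\gamma(2s,\phi\otimes\phi^\vee,\psi)/s$ tends to a positive multiple of $\omega_\pi(-1)$, and the formula follows.
\end{proof}

\subsection{The sign of the self-duality}

We compute $c(\pi)$ by applying Proposition \ref{prop parity} to the split algebra $E$. For this we compare linear and Shalika periods, by the unfolding of \cite[\S9.5]{SV}. If $A=\mathcal M_2(A')$, the Shalika subgroup $\mathcal S$ consists of the elements $\diag(a,a)u(x)$, and it carries the character $\theta=\mu(a)\psi(\Trd x)$.

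\begin{lemma}\label{lem shalika}
Let $F$ be $p$-adic, $E$ split and $r$ even. Then $\pi$ is distinguished if and only if $\Hom_{\mathcal S}(\pi,\theta)\neq0$.
\end{lemma}
\begin{proof}
Let $Q=H\ltimes u(A')$, with $H$ block diagonal. The representation of $Q$ unitarily induced from $\chi$ acts on $L^2(A')$. The invertible elements of $A'$ form a single $H$-orbit of full measure. So the Fourier transform identifies this representation with the one unitarily induced from $\theta$. Inducing to $G$, we get $L^2(H\bs G,\chi)\simeq L^2(\mathcal S\bs G,\theta)$. By Proposition \ref{prop dist}, it remains to see that any $\lambda\in\Hom_{\mathcal S}(\pi,\theta)$ has square-integrable coefficients (compare \cite{BPW}). By the Iwasawa decomposition, this means that
\[\int_{A'^\times}|\lambda(\pi(\diag(a,1))v)|^2\nu(a)^{-n}d^\times a<\infty\qquad\text{for all }v\in\pi.\]

Equivariance under $u(A')$ shows that the integrand vanishes unless $a$ lies in a compact subset of $A'$. For such $a$, conjugation by $\diag(a,1)^{-1}$ keeps small the small elements of the form $\left(\begin{smallmatrix}1&0\\ *&*\end{smallmatrix}\right)$. Together with $\mathcal S$, these elements fill a neighbourhood of $1$. So we may replace $\lambda$ by a smooth linear form. In the same range, the product of $\nu(a)^{-n}$ and the volume of the Cartan double coset of $a$ is comparable to the volume of the Cartan double coset of $\diag(a,1)$ in $G$. The bound $O(\Xi\sigma^{-m})$ then gives convergence.
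\end{proof}

For $\mu=1$ the next result is due to Prasad and Ramakrishnan (\cite{PR}).

\begin{proposition}\label{prop sign}
One has $c(\pi)=\mu(-1)^n$ if $\pi$ is $\mu$-symplectic, and $c(\pi)=(-1)^r\mu(-1)^n$ if $\pi$ is $\mu$-orthogonal.
\end{proposition}
\begin{proof}
Take $E=F\times F$ and $\chi=(\mu,1)$, so that $\epsilon(\pi,\chi)=1$. If $r$ is odd there is no balanced $\iota$, so $k(\pi)=0$ and Proposition \ref{prop parity} gives the result.

Next suppose $D=F$, and put $a=\diag(-1,1,\dots,-1,1)$. On the Whittaker model the pairing is
\[b(W,W')=\int W(p)W'(ap)\mu(p)^{-1}dp,\]
the integral being over the mirabolic subgroup modulo the upper unipotent matrices. This is \cite{Ber} for $p$-adic fields, and is classical for $\GL_2(\RR)$. The substitution $p\mapsto ap$ gives $c(\pi)=\mu(\det a)=\mu(-1)^n$.

In the remaining case $F$ is $p$-adic and $r$ is even. Let $\pi'$ be the transfer of $\pi$ to $\GL_N(F)$. By \cite[Theorem 1.2]{BPW}, for any character $\mu$ the dimension of $\Hom_{\mathcal S}(\cdot,\theta)$ is the same for $\pi$ and $\pi'$. So $k(\pi)=k(\pi')$, by Lemma \ref{lem shalika} and Proposition \ref{prop dist}. Proposition \ref{prop parity} now gives $c(\pi)=c(\pi')$.
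\end{proof}

\begin{theorem}\label{thm pole}
Let $\pi$ be any discrete series of $G$. Then $J_\pi(s)$ has a pole at $s=0$ if and only if $\pi$ is $\mu$-symplectic and $\epsilon(\pi,\chi)=(-1)^r$.
\end{theorem}
\begin{proof}
By Proposition \ref{prop selfdual}, we may assume that $N$ is even and $\pi\simeq\pi^*$. We insert Proposition \ref{prop sign} and Lemma \ref{lem eps} in Proposition \ref{prop parity}. This gives $(-1)^{k(\pi)}=1$ in the $\mu$-orthogonal case, and $(-1)^{k(\pi)}=-(-1)^r\epsilon(\pi,\chi)$ in the $\mu$-symplectic case. We conclude because $k(\pi)\leq1$.
\end{proof}

\section{The local conjecture}\label{sec PTB}

We return to the setting of the beginning of the introduction, where $\chi$ need not be unitary.

\begin{theorem}\label{thm PTB}
Let $E/F$ be a quadratic extension of $p$-adic fields, $\chi$ any character of $E^\times$, and $\pi$ an irreducible representation of $G$.
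\begin{enumerate}
\item If $\pi$ is essentially square-integrable, then $\Hom_H(\pi,\chi)\neq0$ if and only if conditions {\rm(i)} and {\rm(ii)} hold.
\item Suppose that $\Hom_H(\pi,\chi)\neq0$, and let $\Delta_1\times\dots\times\Delta_k$ be the standard module over $\pi$. Then there is an involution $\tau$ of $\{1,\dots,k\}$ such that $\Delta_{\tau(i)}\simeq\mu\Delta_i^\vee$ for all $i$, and such that $\Delta_i$ satisfies {\rm(i)} and {\rm(ii)} for its own group whenever $\tau(i)=i$. In particular $\pi$ satisfies {\rm(i)} and {\rm(ii)}.
\item If $\pi$ has generic transfer, the existence of such an involution implies that $\Hom_H(\pi,\chi)\neq0$.
\end{enumerate}
\end{theorem}
\begin{proof}
The character $|\chi|$ of $H$ is the restriction of a power of $\nu$, so after twisting we may assume that $\chi$ is unitary. Either side of (1) then forces $\pi$ to be unitary, and (1) follows from Theorem \ref{thm pole}, Proposition \ref{prop dist} and Lemma \ref{lem eps}.

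For (2) we use an ordering argument of Gurevich (\cite{Gur}), as is done in \cite{BM}. Let $a(\Delta)\leq b(\Delta)$ be the extreme exponents in the cuspidal support of a segment $\Delta$, so that $b(\Delta^*)=-a(\Delta)$. We may order the standard module so that $b(\Delta_1)\geq\dots\geq b(\Delta_k)$. It is distinguished, so Proposition \ref{prop mackey} provides pieces $\Delta_{ij}$. By (1), the relation $\Delta_{ji}\simeq\Delta_{ij}^*$ also holds for $i=j$.

If $\Delta_{1j}$ and $\Delta_{1j'}$ were both non-empty with $j<j'$, we would have
\[b(\Delta_j)=b(\Delta_{j1})=-a(\Delta_{1j})<-a(\Delta_{1j'})=b(\Delta_{j'}),\]
contrary to our ordering. So $\Delta_1=\Delta_{1j}$ for a single $j$. If $\Delta_{jl}$ were non-empty for some $l>1$, we would have
\[b(\Delta_l)\geq b(\Delta_{lj})=-a(\Delta_{jl})>-a(\Delta_{j1})=b(\Delta_1),\]
which is again impossible. So $\Delta_j=\Delta_{j1}\simeq\Delta_1^*$. We remove the indices $1$ and $j$, and obtain $\tau$ by induction.

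It remains to check (i) and (ii) for a pair $\Delta,\Delta^*$, whose contribution to $r$ is even. The representation $\phi_\Delta\oplus\mu\phi_\Delta^\vee$ is symplectic with similitude character $\mu$. Its tensor product with $\Ind_E^F\chi^{-1}$ is $V\oplus V^\vee$, where $V=\phi_\Delta\otimes\Ind_E^F\chi^{-1}$. Its root number is therefore $\det V(-1)=(\eta\mu)(-1)^{\dim\phi_\Delta}$, as required.

In (3), $\pi$ is the product of the $\Delta_i$ in any order. Each $\Delta\times\Delta^*$ is distinguished by the leading term of $J_\Delta(s)$ at $s=0$, and we conclude by (1) and (\ref{eq closed}).
\end{proof}

\section{The global case}\label{sec global}

\subsection{Normalized local periods}

Let $F$ be local, with $E$ possibly split, and put $J_\pi^\natural(s)=\cL(s,\pi)^{-1}J_\pi(s)$.

\begin{proposition}\label{prop normalized}
Let $\pi=\Delta_1\times\dots\times\Delta_k$, where $\Delta_i$ is a segment of $\GL_{r_i}(D)$ with exponent in $(-\frac12,\frac12)$. Then $J_\pi^\natural$ is holomorphic at $s=0$. Moreover $J_\pi^\natural(0)\neq0$ if and only if $\epsilon(\Delta_i,\chi)=(-1)^{r_i}$ for every $i$ such that $\Delta_i$ is $\mu$-symplectic.
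\end{proposition}
\begin{proof}
By Lemma \ref{lem mult}, the form $J^\natural_\pi(s)$ is the composite of $J^\natural_{\Delta_1}(s)*\dots*J^\natural_{\Delta_k}(s)$ with operators $R(\nu^s\Delta_j,\nu^{-s}\Delta_i^*)$, which are holomorphic and bijective at $s=0$. So it suffices to study $J^\natural_\Delta(s)$ for a discrete series $\Delta$ and $|\re s|<\frac12$.

For $\re s>0$, both $J_\Delta(s)$ and $\cL(s,\Delta)$ are holomorphic and non-zero. Theorem \ref{thm FE} says that $J_\Delta^\natural(s)$ and $J^\natural_{\Delta^*}(-s)\circ R(\nu^s\Delta,\nu^{-s}\Delta^*)$ differ by an entire function without zeros. So $J^\natural_\Delta(s)$ is also holomorphic and non-zero for $-\frac12<\re s<0$. For $\re s=0$, the function $\cL(s,\Delta)$ has a simple pole if $\nu^s\Delta$ is $\mu$-symplectic, and is finite and non-zero otherwise. We conclude by applying Proposition \ref{prop pole} and Theorem \ref{thm pole} to $\nu^s\Delta$.
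\end{proof}

\subsection{Non-vanishing of periods}

From now on $E/F$ is a quadratic extension of number fields, $A$ is a central simple $F$-algebra of degree $2n$ containing $E$, and $\chi$ is a unitary Hecke character of $E$. Let $\Pi$ be a cuspidal representation of $G(\bA)$ with central character $\mu^n$ and cuspidal transfer $\Pi'$. We keep the notation of \S\ref{sec eis}. The normalization made there is harmless, since we can twist $\Pi$ and $\chi$ simultaneously.

\begin{lemma}\label{lem residue}
For $\varphi\in\Pi\times\Pi$ one has $\Res_{s=0}J(\varphi,s)=-Y(\varphi)/n$.
\end{lemma}
\begin{proof}
We have
\[M(s)=\frac{L(2s,\Pi'\times\Pi'^\vee)}{L(1+2s,\Pi'\times\Pi'^\vee)}\bigotimes_vR(\nu^s\Pi_v,\nu^{-s}\Pi_v).\]
This $L$-function has a simple pole at $1$, and its root number is $\prod_v\omega_{\Pi_v}(-1)^{N-1}=1$. So the quotient has a negative limit at $s=0$. By Lemma \ref{lem R}, $M(0)$ is a negative scalar, and hence $M(0)=-1$ because $M(0)^2=1$. The Eisenstein series is holomorphic at $s=0$, and we take residues in Proposition \ref{prop MS}.
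\end{proof}

\begin{theorem}\label{thm global}
The period $\cP_\chi$ is non-zero on $\Pi$ if and only if the following three conditions hold.
\begin{enumerate}
\item $L(s,\Pi,\wedge^2\otimes\mu^{-1})$ has a pole at $s=1$.
\item $L(\frac12,\Pi_E\otimes\chi^{-1})\neq0$.
\item For each place $v$, let $d_v$ be the index of $A_v$. Then every irreducible summand $\phi$ of the parameter of $\Pi_v$ which is symplectic with similitude character $\mu_v$ satisfies
\[\epsilon(\tfrac12,\phi\otimes\Ind_{E_v}^{F_v}\chi_v^{-1})=(-1)^{\dim\phi/d_v}\,(\eta_v\mu_v)(-1)^{\dim\phi/2}.\]
\end{enumerate}
\end{theorem}
\begin{proof}
The elements $\iota$ and $-\iota$ are conjugate in $G(F)$, so $\cP_\chi$ and $\cP_{\chi^c}$ vanish together on $\Pi$. Hence $\cP_\chi\neq0$ if and only if $Y\neq0$. By Lemma \ref{lem residue}, this happens if and only if $J$ has a pole at $s=0$ on $\Pi\times\Pi$. In particular it forces $\Pi=\Pi^*$.

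The functions $L(s,V_\pm)$ do not vanish at $s=1$ (\cite{Sha97}). Their product $L(s,\Pi'\times\mu^{-1}\Pi')$ has at most a simple pole there, and has one exactly when $\Pi=\Pi^*$. So (1) also forces $\Pi=\Pi^*$, which we now assume. By the functional equation of $L(s,V_-)$, the function $\cL(s,\Pi)$ has at most a simple pole at $s=0$, and has one exactly when (1) and (2) hold.

By (\ref{eq euler}), $J(\varphi,s)$ is a positive multiple of $\cL(s,\Pi)\prod_{v\in S}J^\natural_{\Pi_v}(s)\varphi_{v,s}$. By Proposition \ref{prop normalized} and Lemma \ref{lem eps}, the forms $J^\natural_{\Pi_v}(s)$ are holomorphic at $0$, and they are all non-zero there exactly when (3) holds.
\end{proof}

For $\chi=1$, a statement similar to the next one is proved in \cite{MOY}.

\begin{corollary}
Let $\Pi'$ be a cuspidal representation of $\GL_{2n}(\bA)$ with central character $\mu^n$ which satisfies {\rm(1)} and {\rm(2)}. Suppose that $\Pi'_v$ is a discrete series or a principal series whenever $E_v$ is a field. Then, for some $A$ containing $E$, the representation $\Pi'$ is the transfer of a cuspidal representation on which $\cP_\chi\neq0$.
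\end{corollary}
\begin{proof}
By (1) we have $\Pi'=\Pi'^*$, and by (2) the local signs $\epsilon(\frac12,V_{0,v},\psi_{E_v})$ have product $1$. A pair of segments $\Delta,\Delta^*$ contributes $1$ to such a sign. So by Lemma \ref{lem eps} the sign is $1$, except at an even number of non-split places where $\Pi_v'$ is a $\mu_v$-symplectic discrete series. Choose $A$ with invariants $\pm1/2n$ at these places and split elsewhere. Then $A$ contains $E$, the representation $\Pi'$ comes from $A^\times$, and (3) holds.
\end{proof}

\subsection{The period formula}

Let $f=\otimes f_v\in\Pi$ be non-zero, and put $\langle f,f\rangle=\int_{[G]}|f|^2$. Take $S$ large enough that $f$ and all the data are unramified outside $S$. For $v\in S$, let $db$ be the measure on $B_v$ which is self-dual for $\psi_v\circ\Trd_A$. Choose any $\Phi_v\in C_c^\infty(B_v)$ with $\Phi_v(0)=1$, and set
\[Z_v(s)=\int_{H(F_v)}\Phi_v(b)\,\frac{\langle\Pi_v(b)f_v,f_v\rangle}{\langle f_v,f_v\rangle}\,\chi_v(b)^{-1}\nu(b)^{s-n}db.\]
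By Lemma \ref{lem zeta}, this is the value of $J_{\Pi_v}(s)$ on a section. So it is meromorphic, and by Proposition \ref{prop normalized} the limit
\[\alpha_v(f_v)=\lim_{s\to0}\gamma(2s,\Pi_v,\wedge^2\otimes\mu_v^{-1},\psi_v)\,Z_v(s)\]
exists.

\begin{theorem}\label{thm formula}
Suppose that $L(s,\Pi,\wedge^2\otimes\mu^{-1})$ has a pole at $s=1$. Then, for Tamagawa measures,
\[\frac{|\cP_\chi(f)|^2}{\langle f,f\rangle}=\frac n2\cdot\frac{\zeta^S_{F,2n}}{(\zeta^S_{E,n})^2}\cdot
\frac{L^S(\frac12,\Pi_E\otimes\chi^{-1})\,\Res_{s=1}L^S(s,\Pi,\wedge^2\otimes\mu^{-1})}{L^S(1,\Pi,\Sym^2\otimes\mu^{-1})}\prod_{v\in S}\alpha_v(f_v).\]
\end{theorem}
\begin{proof}
We have $\Pi=\Pi^*$. By Lemma \ref{lem residue} and (\ref{eq euler}),
\begin{equation}\label{eq final}
Y(\varphi)=-n\,\frac{\zeta^S_{F,2n}}{\zeta^S_{E,2n}}\,\Res_{s=0}\cL(s,\Pi)\prod_{v\in S}J^\natural_{\Pi_v}(0)\varphi_v.
\end{equation}
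Both sides are continuous in the archimedean components, so this holds for all smooth factorizable $\varphi$ which are spherical outside $S$.

We choose $\varphi$ built on the vector $f\otimes\mu\bar f$. Outside $S$ it is spherical. At $v\in S$ it is the value at $s=0$ of a section supported in $P\bar U\xi$, for which the function of Lemma \ref{lem zeta} is $\Phi_v(b)f_v\otimes\mu_v\bar f_v$. The change of variables in that lemma is defined over $F$, so it respects Tamagawa measures by the product formula. The right side of (\ref{eq final}) is therefore
\[-n\,\frac{\zeta^S_{F,2n}}{\zeta^S_{E,2n}}\,\langle f,f\rangle\,\Res_{s=0}\Big(\cL^S(s,\Pi)\prod_{v\in S}Z_v(s)\Big).\]
By (\ref{eq global FE}) we have $L^S(2s,V_-)=L^S(1-2s,V_-)\prod_{v\in S}\gamma(2s,V_{-,v},\psi_v)$. So the last residue equals
\[-\frac12\cdot\frac{L^S(\frac12,V_0)\Res_{s=1}L^S(s,V_-)}{L^S(1,V_+)}\prod_{v\in S}\alpha_v(f_v).\]

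It remains to compute $Y(\varphi)$. At $v\in S$ we integrate over the open cell $\bar u(B_v^-)$, which gives $\Phi_v(0)=1$. Outside $S$ we get the quotient $(\zeta^S_{E,n})^2/\zeta^S_{E,2n}$ of the volumes of the maximal compact subgroups of $H'$ and $P\cap H'$. Finally $\mu=\chi\chi^c$ on $H(\bA)$, so $\cP_{\chi^c}(\mu\bar f)$ is the complex conjugate of $\cP_\chi(f)$. Hence
\[Y(\varphi)=\frac{(\zeta^S_{E,n})^2}{\zeta^S_{E,2n}}\,|\cP_\chi(f)|^2,\]
and the theorem follows.
\end{proof}

\begin{remark}
For $n=1$ the representation $V_-$ is trivial, and $\alpha_v(f_v)$ is the integral of the normalized coefficient against $\chi_v^{-1}$ over $E_v^\times/F_v^\times$. The global factor becomes
\[\frac{\zeta_F^S(2)\,L^S(\frac12,\Pi_E\otimes\chi^{-1})}{2\,L^S(1,\eta)^2\,L^S(1,\Pi,\mathrm{Ad})},\]
and we recover the formula of \cite{Wal}.
\end{remark}

\end{document}
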